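\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\epsilon}

\begin{document}
\title[A growth gap for closed characteristics]{A growth gap for closed characteristics on star-shaped hypersurfaces, with an application to filtered symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nondegenerate star-shaped hypersurface in $\R^{2n}$ either has finitely many prime closed characteristics, or has so many that the sum of the reciprocals of their periods diverges. In the second case the number of those with period at most $T$ exceeds $T/(\log T(\log\log T)^2)$ for arbitrarily large $T$. No convexity, symmetry or index condition is imposed. We also prove a conjecture of \c{C}ineli, Ginzburg and G\"urel: a nondegenerate Reeb flow on such a hypersurface has one-dimensional filtered symplectic homology at every action level exactly when it is dynamically convex and has finitely many prime closed orbits. The tools are a uniform bound on boundary depth, Smith theory for the rotation of loops, and a finiteness theorem for integer combinations of arithmetic progressions with bounded discrepancy.
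\end{abstract}
\maketitle

\section{Introduction}

A smooth closed hypersurface $\Sigma\subset\R^{2n}$ is \emph{star-shaped} if every ray from the origin meets it once and transversally. Its characteristics are then the orbits of a Reeb flow, and every Reeb flow on the standard contact sphere arises in this way. Write $\cP$ for the set of prime closed orbits, $T(x)$ for the period of $x$, and $x^k$ for its $k$-fold iterate. We call $\Sigma$ \emph{nondegenerate} if $1$ is not an eigenvalue of the linearized return map of any closed orbit, prime or not.

The set $\cP$ is never empty \cite{Ra}, and for an irrational ellipsoid it has exactly $n$ elements. It is expected that in the nondegenerate case $\cP$ is infinite as soon as it differs from the ellipsoid's in an essential way. Recent work of \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, \cite{CGG2}, \cite{CGG3} confirms this in several situations. Their arguments derive a contradiction from the finiteness of $\cP$, and so leave open the question of how fast the counting function
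\[ \pi_\Sigma(T)=\#\{x\in\cP\mid T(x)\leq T\} \]
must grow when it is unbounded. Could a new prime orbit appear only very rarely? Our main result shows that this cannot happen in any dimension.

\begin{theorem}\label{maincopy}
Let $\Sigma\subset\R^{2n}$ be a nondegenerate star-shaped hypersurface. Then either $\cP$ is finite, or
\[ \sum_{x\in\cP}\frac{1}{T(x)}=\infty. \]
\end{theorem}

\begin{proof} See Theorem \ref{main}. \end{proof}

\begin{cor}\label{count}
If $\Sigma$ is nondegenerate and $\cP$ is infinite, then
\[ \limsup_{T\to\infty}\ \pi_\Sigma(T)\,\frac{\log T\,(\log\log T)^2}{T}=\infty. \]
\end{cor}

\begin{proof}
Otherwise $\sum_x 1/T(x)=\int_0^\infty\pi_\Sigma(T)T^{-2}\,dT$ would converge.
\end{proof}

Lower bounds of roughly this size are familiar in low dimensions. Hingston \cite{Hi} obtained growth of order $T/\log T$ for closed geodesics on the two-sphere, and Franks and Handel \cite{FH} obtained growth estimates for periodic points of Hamiltonian surface maps. Results on surface maps can be applied to flows in dimension three through surfaces of section, which also underlie the two-or-infinity theorem of \cite{CGHHL}. In higher dimensions, Fernandes and Pering \cite{FP} obtain prime-number growth from a symplectically degenerate maximum, a kind of orbit that a nondegenerate flow does not have. For $n\geq3$ we know of no earlier result that deduces any rate of growth from the infinitude of $\cP$, even for convex $\Sigma$.

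We note the limits of Theorem \ref{maincopy}. It does not determine the size of $\cP$ in the finite case, so it does not prove the $n$-or-$\infty$ conjecture. It bounds $\pi_\Sigma(T)$ from below along a sequence of values of $T$, not for all $T$. We make no claim about degenerate hypersurfaces.

\subsection{Growth forced by an extra orbit}

Theorem \ref{maincopy} turns every criterion for infinitely many orbits on a nondegenerate hypersurface into a quantitative statement. Recall that $\Sigma$ is \emph{dynamically convex} if every closed orbit has Conley--Zehnder index at least $n+1$.

\begin{cor}
Let $\Sigma\subset\R^{2n}$, $n\geq 3$, be nondegenerate and star-shaped. The series $\sum_x1/T(x)$ diverges in each of the following cases:
\begin{itemize}
\item[(i)] some closed orbit has negative mean index;
\item[(ii)] $\Sigma$ is dynamically convex and has more than $2n-3$ prime closed orbits;
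\item[(iii)] $\Sigma$ is dynamically convex and centrally symmetric, and has more than $n$ prime closed orbits.
\end{itemize}
\end{cor}

\begin{proof}
The set $\cP$ is infinite by, respectively, \cite[Theorem B]{CGG2}, \cite[Theorem A]{CGG3}, and \cite[Theorem B]{CGG1}.
\end{proof}

For instance, on a nondegenerate dynamically convex hypersurface in $\R^6$, a fourth prime orbit already forces the growth in Corollary \ref{count}.

\subsection{One-dimensional symplectic homology}

Let $W$ be the domain bounded by $\Sigma$, and let $SH^t(W;\F)$ be its symplectic homology below the action level $t$, over a field $\F$. By \cite[Theorem C]{CGG1}, if the flow is dynamically convex and $\cP$ is finite then $\dim SH^t(W;\F)=1$ for all $t>0$ and all $\F$. It is conjectured in \cite[Section 1.2.3]{CGG2} that the converse holds for nondegenerate flows. Theorem D of that paper derives dynamical convexity from one-dimensionality, and bounds the number of prime orbits whose iterates have indices of constant parity. The finiteness of $\cP$ is left open there, and we supply it.

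\begin{theorem}\label{shcopy}
Let $W\subset\R^{2n}$ be a star-shaped domain with nondegenerate boundary. The following are equivalent:
\begin{itemize}
\item[(i)] $\dim SH^t(W;\F)=1$ for all $t>0$ and all fields $\F$;
\item[(ii)] $\dim SH^t(W;\F)=1$ for all $t>0$ and for $\F=\Q$ and $\F=\F_2$;
\item[(iii)] the Reeb flow is dynamically convex and has finitely many prime closed orbits.
\end{itemize}
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is trivial, and (iii)$\Rightarrow$(i) is \cite[Theorem C]{CGG1}. Given (ii), dynamical convexity is \cite[Theorem D(ii)]{CGG2} and finiteness is Theorem \ref{sh} below.
\end{proof}

Here is an outline of the proof of Theorem \ref{maincopy}. To each period $t$ we attach a finite-dimensional space with a circle action, whose homology changes only when $t$ is the period of a closed orbit. Every reduced homology class dies within a fixed time $\beta$. In the terminology of Usher \cite{U}, this is a bound on boundary depth. Its analogue for symplectic homology appears in \cite{GS}. Playing such a bound against the Smith inequality is an idea of Shelukhin \cite{Sh}, which was brought to Reeb flows in \cite{CGG1}. We find that it needs only the convergence of $\sum 1/T(x)$, and that it then produces long intervals on which the Smith inequality is an equality.

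On these intervals the circle acts trivially on homology. For large primes this forces almost all good orbits (see Section \ref{background}) to act in the same way, by raising the degree of one class by two. Localization at large primes is also used in Wang's work \cite{Wa} on closed geodesics. Since there are boundedly many classes, the number of good orbits of period at most $t$ stays very close to a linear function.

The last step is arithmetic. The number of good orbits has the form $\sum_a c(a)\lfloor t/a\rfloor$ with integer coefficients, and we show that such a sum can be this close to linear only if finitely many coefficients are nonzero. This step takes the place of the simultaneous recurrence of all orbits used in \cite{CGG1}, which is unavailable when $\cP$ is infinite. It leaves only an infinite cascade of period doublings, which is excluded using coefficients in $\F_2$.

The paper is organized as follows. Section \ref{background} sets up the finite-dimensional model. Section \ref{depthsec} proves the depth bound, and Section \ref{smithsec} contains the Smith theory. The arithmetic result occupies Section \ref{arithsec}, which is independent of the sections before it. Theorem \ref{maincopy} is proven in Section \ref{mainsec}. Floer theory enters only in Section \ref{shsec}, where we complete the proof of Theorem \ref{shcopy}.

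\section{Background from Morse theory}\label{background}

Fix a nondegenerate star-shaped hypersurface $\Sigma\subset\C^n=\R^{2n}$. Let $H\colon\C^n\to\R$ be positively homogeneous of degree two with $H^{-1}(1)=\Sigma$. It is $C^1$, and smooth away from $0$. There are constants $h,\ell>0$ such that $H(z)\geq h|z|^2$ and $\nabla H$ is $\ell$-Lipschitz. The flow of $\dot z=i\nabla H(z)$ commutes with dilations and restricts to the Reeb flow on $\Sigma$. By nondegeneracy, only finitely many closed orbits have period below a given bound. A number $t>0$ is \emph{regular} if it is not the period of a closed orbit.

Write $\mu(y)$ for the Conley--Zehnder index of a closed orbit $y$ and $\hat\mu(y)$ for its mean index. The \emph{slope} of $x\in\cP$ is $\rho(x)=\hat\mu(x)/T(x)$. We use the standard estimates (see \cite{SZ}, \cite{Lo})
\begin{equation}\label{index}
|\mu(x^k)-\rho(x)\,kT(x)|\leq n-1,\qquad |\rho(x)|\leq R,
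\end{equation}
where $R$ depends only on $n$ and on the bound $\ell$ for the Hessian of $H$. The orbit $x^k$ is \emph{good} if $\mu(x^k)\equiv\mu(x)$ modulo $2$, and \emph{bad} otherwise. Odd iterates are always good. Either all even iterates of $x$ are good or all are bad, and in the latter case $x$ is called \emph{alternating}.

We now recall the saddle point reduction of Amann, Conley and Zehnder \cite{AZ}, \cite{CZ}. For related homogeneous and equivariant constructions see \cite{Gi}, \cite{Vi}. Let $S^1=\R/\Z$. On loops $z\colon S^1\to\C^n$ of Sobolev class $W^{1,2}$ put
\[ \cD z=-i\dot z,\qquad Q(z)=\tfrac12\langle\cD z,z\rangle, \]
where $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the real $L^2$ inner product. A \emph{weight} is a continuous function $b\colon S^1\to[0,\infty)$, and its action functional is
\[ \cA_b(z)=Q(z)-\int_{S^1}b(\theta)H(z(\theta))\,d\theta. \]
Let $E_N$ be the space of loops whose Fourier modes $j$ satisfy $|j|\leq N$, and let $P_N$ be the orthogonal projection onto it.

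Suppose that $\pi(N+1)\geq\ell\max b$, and let $s\in[0,1]$. For $v\in E_N$, the contraction principle gives a unique $w\perp E_N$ with
\[ \cD w=s(1-P_N)\big(b\,\nabla H(v+sw)\big). \]
As an element of $W^{1,2}$, this $w$ is locally Lipschitz in $(v,b,s)$ and positively homogeneous in $v$. Define
\[ f^N_{b,s}(v)=Q(v+w)-\int_{S^1}b\,H(v+sw). \]
The right side is stationary in $w$. Hence $f^N_{b,s}$ is $C^1$, with gradient $\cD v-P_N(b\nabla H(v+sw))$, and its derivative with respect to $b$ in the direction $b_1$ is $-\int b_1H(v+sw)$. In particular $f^N_{b,s}$ is nonincreasing in $b$. Its critical points correspond to the solutions $z=v+w$ of
\begin{equation}\label{crit}
\cD z=\Pi\big(b\,\nabla H(\Pi z)\big),
\end{equation}
where $\Pi=P_N+s(1-P_N)$. Note that $f^N_{b,0}$ is just the restriction of $\cA_b$ to $E_N$. Put
\[ Y^N_{b,s}=\{v\in E_N\mid \|v\|=1,\ f^N_{b,s}(v)\leq0\}. \]
When $b$ is a constant $t>0$ and $s=1$ we write $f^N_t$ and $Y^N_t$. The space $Y^N_t$ is nonempty, increases with $t$, and is invariant under rotation of loops.

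If a function homogeneous of degree two has no nonzero critical point, then by Euler's identity $0$ is a regular value of its restriction to the unit sphere. The next lemma says when this applies.

\begin{lemma}\label{nocrit}
Let $\mathcal B$ be a $C^0$-compact set of weights, each having regular integral. There is $N_0$ with the following property. If $b\in\mathcal B$, and $\Pi$ is a Fourier multiplier whose symbol takes values in $[0,1]$ and equals $1$ for $|j|\leq N_0$, then the only solution of \eqref{crit} is $z=0$.
\end{lemma}

\begin{proof}
Otherwise there are $b_i\in\mathcal B$, multipliers $\Pi_i$ tending strongly to the identity, and solutions with $\|z_i\|=1$. The equation bounds $z_i$ in $W^{1,2}$. After passing to a subsequence, $z_i\to z$ in $L^2$ and $b_i\to b\in\mathcal B$ uniformly. Then $z\neq0$ and $\dot z=ib\nabla H(z)$. So $z(0)\neq 0$ is fixed by the flow of $H$ at time $\int b$, which contradicts regularity.
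\end{proof}

\begin{lemma}\label{htopy}
Let $f_s\geq f'_s$, $s\in[0,1]$, be $C^1$-continuous families of $C^1$ functions on a closed manifold, all having $0$ as a regular value. Then the homology groups of $\{f_s\leq0\}$ and $\{f'_s\leq0\}$ over a field, and the rank of the map between them induced by inclusion, do not depend on $s$.
\end{lemma}

\begin{proof}
Fix $s_0$. There is $\ep>0$ such that for $s$ near $s_0$ we have $|f_s-f_{s_0}|\leq\ep$ and $f_s$ has no critical value in $[-2\ep,2\ep]$, and likewise for $f'_s$. In the chain
\[ \{f_{s_0}\leq-\ep\}\subset\{f_s\leq0\}\subset\{f_{s_0}\leq\ep\}\subset\{f_s\leq2\ep\} \]
any two consecutive inclusions compose to a homotopy equivalence, so the middle inclusion is one. The same holds for $f'$. These two equivalences identify the map in question with the one induced by $\{f_{s_0}\leq\ep\}\subset\{f'_{s_0}\leq\ep\}$.
\end{proof}

\begin{definition}
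For $t$ regular and $p$ prime, set
\[ d_m(t;p)=\dim\widetilde H_{m+2nN+n-1}(Y^N_t;\F_p)\quad(N\text{ large}),\qquad d(t;p)=\sum_md_m(t;p). \]
\end{definition}

These numbers do not depend on $N$ once it is large. Indeed, the two lemmas allow us to replace $f^N_t$ by $f^N_{t,0}$. They also apply to the family
\[ v\mapsto Q(v)-t\int H\big(P_Nv+s(v-P_Nv)\big),\qquad v\in E_{N+1}. \]
This family joins $f^{N+1}_{t,0}$ to the direct sum of $f^N_{t,0}$ and a nondegenerate quadratic form of index $2n$. Adding such a form replaces the sublevel set in the sphere, up to homotopy, by its join with $S^{2n-1}$, and so shifts reduced homology by $2n$.

For a pair of $S^1$-spaces, let $\Delta\colon H_m\to H_{m+1}$ be the operator obtained by crossing with the fundamental class of $S^1$ and applying the action. It commutes up to sign with the maps in the exact sequence of the pair.

\begin{prop}\label{cross}
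Let $t_-<t_+$ be regular, and suppose that all closed orbits with period in $(t_-,t_+)$ have the same period. For large $N$, and with degrees lowered by $2nN+n-1$, there is a decomposition
\[ H_*(Y^N_{t_+},Y^N_{t_-};\F_p)\cong\bigoplus_{t_-<T(y)<t_+}\Lambda(y) \]
compatible with $\Delta$, with the following properties.
\begin{itemize}
\item[(i)] If $y$ is bad and $p$ is odd, then $\Lambda(y)=0$.
\item[(ii)] Otherwise $\Lambda(y)$ has a basis $\check y,\hat y$ in degrees $\mu(y)$ and $\mu(y)+1$.
\item[(iii)] If $y=x^k$ is good, with $x\in\cP$, then $\Delta\check y=\pm k\hat y$ and $\Delta\hat y=0$.
\end{itemize}
\end{prop}

\begin{proof}
We first record how iteration acts. The loops fixed by $\Z/k\subset S^1$ are those of the form $z(\theta)=\bar z(k\theta)$, and $\cA_{kt}(z)=k\cA_t(\bar z)$. By the uniqueness of $w$,
\begin{equation}\label{fixed}
(E_N)^{\Z/k}\cong E_{\lfloor N/k\rfloor},\qquad f^N_{kt}\big|_{(E_N)^{\Z/k}}=k\,f_t^{\lfloor N/k\rfloor}.
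\end{equation}

On the unit sphere we have $\partial_tf^N_t<0$. So on the region where $f^N_{t_-}\geq0\geq f^N_{t_+}$, the equation $f^N_{\tau(v)}(v)=0$ defines an invariant $C^1$ function $\tau$, and $Y^N_t=Y^N_{t_-}\cup\{\tau\leq t\}$. By Euler's identity, $v$ is critical for $\tau$ exactly when it is critical for $f^N_{\tau(v)}$. Thus each closed orbit $y=x^k$ with period in $(t_-,t_+)$ gives one critical circle, with stabilizer $\Z/k$, and there are no other critical points.

The corresponding loop $z$ avoids the origin, so $f^N_t$ and $\tau$ are smooth near this circle. By nondegeneracy, the periodic solutions of the linearized equation are spanned by $z$ and $\dot z$. The first is the radial direction, so the circle is a nondegenerate critical manifold of $\tau$. Its index is that of the Hessian of $f^N_{T(y)}$, which is $2nN+n-1+\mu(y)$ by the description of the Conley--Zehnder index through the reduced functional \cite{CZ}, \cite{Lo}.

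Equivariant Morse theory \cite{Was} now gives the decomposition, with $\Lambda(y)$ the homology of $S^1\times_{\Z/k}(U,\partial U)$, where $U$ is the unit disc in the negative eigenspace. A generator of $\Z/k$ preserves the orientation of $U$ exactly when its fixed subspace has even codimension. By \eqref{fixed} that codimension is congruent to $\mu(x^k)-\mu(x)$ modulo $2$. So the disc bundle is orientable exactly when $y$ is good, which gives (i) and (ii). Part (iii) holds because $S^1\times U\to S^1\times_{\Z/k}U$ has degree $k$.
\end{proof}

In particular, $d_m(t;p)$ is constant on each interval of regular numbers.

\section{The boundary depth}\label{depthsec}

Displaceability bounds the boundary depth of Hamiltonian Floer complexes \cite{U}, and there is a corresponding bound in symplectic homology \cite{GS}. In our model the bound has a direct proof: we push every loop in one fixed direction.

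\begin{prop}\label{depth}
There is a constant $\beta$, depending only on $\Sigma$, such that if $t$ and $t'\geq t+\beta$ are regular and $N$ is large, then $Y^N_t\subset Y^N_{t'}$ induces the zero map on reduced homology over every field.
\end{prop}

\begin{proof}
Choose a smooth loop $e$ supported in $(\frac12,1)$ with $Q(e)=1$. Choose weights $\alpha$ and $\gamma$ of integral $1$, with $\alpha$ supported in $[0,\frac12]$ and $\gamma\geq1$ on the support of $e$. Set $K=\|\cD e\|^2/(2h)$ and $\beta=K+1$, and define
\[ b=t\alpha,\qquad b'=t\alpha+K\gamma+(t'-t-K). \]
Then $b\leq b'$, $\int b=t$ and $\int b'=t'$. Move $s$ from $1$ to $0$, and then move the pair of weights linearly from $(t,t')$ to $(b,b')$. By Lemmas \ref{nocrit} and \ref{htopy}, it suffices to show that $Y^N_{b,0}$ is contractible in $Y^N_{b',0}$ for large $N$.

Let $z$ be any loop, let $\lambda\geq0$, and put $u=z+\lambda e$. We have $Q(z)=Q(u)-\lambda\langle\cD e,u\rangle+\lambda^2$, and $u=z$ on the support of $\alpha$. Hence
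\[ \cA_{b'}(u)-\cA_b(z)\leq\lambda\langle\cD e,u\rangle-\lambda^2-K\int\gamma H(u)-\int H(u). \]
Moreover
\[ \lambda\langle\cD e,u\rangle\leq\frac{\lambda^2}{2}+\frac{\|\cD e\|^2}{2}\int_{\operatorname{supp}e}|u|^2\leq\frac{\lambda^2}{2}+K\int\gamma H(u). \]
Therefore
\begin{equation}\label{push}
\cA_{b'}(z+\lambda e)\leq\cA_b(z)-\tfrac12\lambda^2-h\|u\|^2.
\end{equation}

Let $e_N=P_Ne$, so that $r_N=e_N-e$ tends to zero in $W^{1,2}$. We have $Q(u+\lambda r_N)-Q(u)=\lambda\langle\cD r_N,u\rangle+\lambda^2Q(r_N)$, and $\nabla H$ is Lipschitz. So replacing $e$ by $e_N$ changes the left side of \eqref{push} by at most $\ep_N(\lambda^2+\|u\|^2)$, where $\ep_N\to0$ independently of $z$ and $\lambda$. For large $N$ we conclude that
\[ \cA_{b'}(z+\lambda e_N)<0\quad\text{whenever }\cA_b(z)\leq0,\ \lambda\geq 0\text{ and }(z,\lambda)\neq(0,0). \]
In particular $z+\lambda e_N\neq0$ for such pairs. Normalizing $(1-\lambda)v+\lambda e_N$, for $\lambda\in[0,1]$, gives the required contraction.
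\end{proof}

\begin{cor}\label{depthcor}
Let $t$ be regular and $p$ prime.
\begin{itemize}
\item[(i)] $d(t;p)$ is at most twice the number of closed orbits with period in $(t,t+\beta]$.
\item[(ii)] If $d_m(t;p)\neq0$, then some $x\in\cP$ has an iterate with period in $(t,t+\beta]$ and satisfies $|m-\rho(x)t|\leq n+\beta R$.
\end{itemize}
\end{cor}

\begin{proof}
Take $t'>t+\beta$ such that $(t+\beta,t']$ consists of regular numbers. By Proposition \ref{depth}, the connecting map $H_{*+1}(Y^N_{t'},Y^N_t)\to\widetilde H_*(Y^N_t)$ is onto. Applying Proposition \ref{cross} at each period in $(t,t')$ gives (i). It also shows that if $d_m(t;p)\neq0$ then some orbit with period in $(t,t+\beta]$ has index $m$ or $m+1$. Now (ii) follows from \eqref{index}.
\end{proof}

\section{Smith theory and the circle action}\label{smithsec}

We use the following classical result of Smith, Floyd and Borel; see \cite[Chapter VII, Theorem 1.6]{Br}. If $\Z/p$ acts on a compact manifold $Y$, possibly with boundary, then
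\[ \dim H^*(Y^{\Z/p};\F_p)\leq\dim H^*(Y;\F_p), \]
and in the case of equality the spectral sequence of the Borel fibration over $B(\Z/p)$ degenerates at its second page.

\begin{prop}\label{smith}
If $pt$ is regular, then so is $t$, and $d(t;p)\leq d(pt;p)$. If equality holds, then $\Delta=0$ on $H_*(Y^N_{pt};\F_p)$ for all large $N$.
\end{prop}

\begin{proof}
A multiple of a period is a period, so $t$ is regular. By \eqref{fixed}, the fixed set of $\Z/p$ in $Y^N_{pt}$ is $Y_t^{\lfloor N/p\rfloor}$. Both spaces are nonempty, so the inequality follows.

In the Borel spectral sequence for the whole circle, the second differential of a class $a\in H^*(Y^N_{pt};\F_p)$ is $\pm\mathsf u\otimes\Delta^*a$, where $\mathsf u$ generates $H^2(BS^1;\F_p)$. By naturality the same formula holds for $\Z/p$, with $\mathsf u$ replaced by its restriction to $B(\Z/p)$. This restriction is nonzero. So degeneration for $\Z/p$ gives $\Delta^*=0$.
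\end{proof}

Define
\[ G(t)=\#\{\text{good closed orbits of period at most }t\}, \]
counting iterates as well as prime orbits.

\begin{prop}\label{move}
In the setting of Proposition \ref{cross}, let $p$ be odd. Suppose that $d(t_\pm;p)=d(t_\pm/p;p)$ for both signs, and that no orbit $x^k$ with period in $(t_-,t_+)$ has $p\mid k$. Then
\begin{equation}\label{moveeq}
d_m(t_+;p)-d_m(t_-;p)=\#\{y\mid\mu(y)=m-1\}-\#\{y\mid\mu(y)=m+1\},
\end{equation}
where $y$ ranges over the good orbits with period in $(t_-,t_+)$. Consequently $\sum_mm\,d_m(t;p)$ increases by $2(G(t_+)-G(t_-))$ from $t_-$ to $t_+$.
\end{prop}

\begin{proof}
Let $\Lambda=\bigoplus_y\Lambda(y)$, and consider the exact sequence
\[ \cdots\to H_*(Y^N_{t_-})\to H_*(Y^N_{t_+})\xrightarrow{\ j\ }\Lambda_*\xrightarrow{\ \partial\ }H_{*-1}(Y^N_{t_-})\to\cdots. \]
By Proposition \ref{smith}, $\Delta$ vanishes on the homology of both spaces. Therefore, inside $\Lambda$,
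\[ \operatorname{im}\Delta\subset\ker\partial=\operatorname{im}j\subset\ker\Delta. \]
By Proposition \ref{cross} and the hypothesis on $k$, both $\operatorname{im}\Delta$ and $\ker\Delta$ are the span of the classes $\hat y$. So this span is $\operatorname{im}j$, and $\partial$ is injective on the span of the classes $\check y$. Each good $y$ thus creates a class in degree $\mu(y)+1$ and kills one in degree $\mu(y)-1$.
\end{proof}

\begin{remark}
Knowing only that $d(t_+;p)=d(t_-;p)$ would not be enough. If two orbits had the same period, one could create two classes while the other killed two. The vanishing of $\Delta$ excludes this.
\end{remark}

\section{From bounded discrepancy to finiteness}\label{arithsec}

In this section and the next, $I$ denotes a nonempty bounded open interval in $(0,\infty)$, and $|\cdot|$ applied to a set denotes Lebesgue measure.

\begin{lemma}\label{avg}
Let $(a_i)$ be a family of positive numbers with $\sum1/a_i<\infty$, and let $L>0$. Let $\nu(t)$ be the number of pairs $(i,k)$ with $k\geq1$ and $ka_i\in[t,t+L]$. Then for every $I$,
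\[ \limsup_{r\to\infty}\frac1{|rI|}\int_{rI}\nu(t)\,dt\leq L\sum_i\frac1{a_i}. \]
\end{lemma}

\begin{proof}
Each pair contributes at most $L$ to the integral. An index $i$ occurs in at most $1+(|rI|+L)/a_i$ contributing pairs, and occurs only if $a_i\leq r\sup I+L$. The number of such indices is $o(r)$, because $\#\{i\mid M<a_i\leq T\}\leq T\sum_{a_i>M}1/a_i$ for all $M$ and $T$.
\end{proof}

\begin{definition}
A measurable set $E\subset(0,\infty)$ is \emph{sparse} if for each $\ep>0$ there are an interval $I$ and numbers $r_j\to\infty$ with $|E\cap r_jI|\leq\ep|r_jI|$ for all $j$.
\end{definition}

For a function $\Phi$ on $(0,\infty)$ and $L>0$, write
\[ \delta_L\Phi(t)=\Phi(t+2L)-2\Phi(t+L)+\Phi(t). \]
The proof of the next result uses the Fourier expansion of sums of sawtooth functions, a device that goes back at least to Franel \cite{Fr}.

\begin{prop}\label{arith}
Let $c\colon(0,\infty)\to\Z$ satisfy $\sum_a|c(a)|/a<\infty$, and put
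\[ \Phi(t)=\sum_ac(a)\lfloor t/a\rfloor. \]
Suppose that there is a constant $B$ such that, for every $L>0$, the set where $|\delta_L\Phi|>B$ is sparse. Then $c$ has finite support.
\end{prop}

\begin{proof}
Let $A$ be the support of $c$. Since $c$ is integer-valued, $A$ has finitely many elements below any bound. Let $\mathbb T$ be the closure of the one-parameter subgroup $t\mapsto(t/a)_{a\in A}$ in $(\R/\Z)^A$, with its Haar probability measure. Each coordinate $\omega_a\colon\mathbb T\to\R/\Z$ is a surjective homomorphism, hence is uniformly distributed.

Fix $L$. The function
\[ g_a(\omega)=\lfloor\omega+2L/a\rfloor-2\lfloor\omega+L/a\rfloor+\lfloor\omega\rfloor \]
is $1$-periodic. It is the difference of two nonnegative functions of mean $L/a$, so its $L^1$ norm is at most $2L/a$. Hence the functions $g^M=\sum_{a\leq M}c(a)g_a(\omega_a)$ converge in $L^1(\mathbb T)$, as $M\to\infty$, to a function $g$.

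We claim that $|g|\leq B$ almost everywhere. Let $\ep>0$, and choose $I$ and $r_j$ as in the definition of sparseness. The value of $g^M$ at $(t/a)_a$ equals $\delta_L\Phi(t)$ unless $[t,t+2L]$ contains a multiple of some $a\in A$ with $a>M$. The set $\{|g^M|>B\}$ has boundary of measure zero, since $g^M$ is locally constant off finitely many level sets of coordinates. The translation flow on $\mathbb T$ is uniquely ergodic. So the measure of this set is the limit of the proportion of time that the subgroup spends in it during $r_jI$. By Lemma \ref{avg} this is at most
\[ \ep+2L\sum_{a\in A,\ a>M}\frac1a. \]
Letting $\ep\to0$ and then $M\to\infty$ proves the claim.

The character $e^{2\pi im\omega_a}$ of $\mathbb T$ restricts to $t\mapsto e^{2\pi i\xi t}$ with $\xi=m/a$, and it is determined by this \emph{frequency} $\xi$. The Fourier series of the fractional part gives
\[ g_a(\omega)=\sum_{m\neq0}\frac{(e^{2\pi imL/a}-1)^2}{2\pi im}\,e^{2\pi im\omega}. \]
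For every real $a>0$ define the absolutely convergent sum
\[ \tilde c(a)=\sum_{m\geq1}\frac{c(ma)}m, \]
which vanishes for all but countably many $a$. When it is nonzero, $1/a$ is the frequency of a character. By $L^1$ convergence, the Fourier coefficient of $g$ at that character is
\[ \frac{(e^{2\pi iL/a}-1)^2}{2\pi i}\,\tilde c(a). \]
Bessel's inequality now gives, for every finite set $A'\subset(0,\infty)$,
\[ \sum_{a\in A'}16\sin^4(\pi L/a)\,\tilde c(a)^2\leq4\pi^2B^2. \]
This holds for all $L>0$, and $16\sin^4$ has mean $6$. Averaging over $L$ and then enlarging $A'$, we obtain
\begin{equation}\label{elltwo}
\sum_{a>0}\tilde c(a)^2\leq\tfrac23\pi^2B^2<\infty.
\end{equation}

It remains to recover $c$ from $\tilde c$. Let $q$ be the product of the primes up to $M$. For $m\mid q$, let $\varsigma(m)$ be $1$ or $-1$ according as $m$ has an even or odd number of prime factors. By inclusion and exclusion,
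\[ \sum_{m\mid q}\frac{\varsigma(m)}m\,\tilde c(ma)=\sum_{\substack{l\geq1\\ \gcd(l,q)=1}}\frac{c(la)}l. \]
As $M\to\infty$ the right side tends to $c(a)$, by absolute convergence. The Cauchy--Schwarz inequality, applied to the left side, therefore yields
\[ c(a)^2\leq\frac{\pi^2}6\sum_{a'\geq a}\tilde c(a')^2. \]
By \eqref{elltwo} the right side tends to zero as $a\to\infty$. Since $c(a)$ is an integer, it vanishes for all large $a$.
\end{proof}

\section{Finitely many prime orbits}\label{mainsec}

A prime orbit $x$ contributes $\lfloor t/T(x)\rfloor$ to $G(t)$, less $\lfloor t/(2T(x))\rfloor$ if it is alternating. So $G(t)=\sum_ac(a)\lfloor t/a\rfloor$, where
\begin{equation}\label{coef}
c(a)=\#\{x\in\cP\mid T(x)=a\}-\#\{x\in\cP\text{ alternating}\mid 2T(x)=a\}.
\end{equation}
Proposition \ref{arith} thus gives the following criterion.

\begin{lemma}\label{criterion}
Suppose that
\begin{itemize}
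\item[(a)] $\sum_{x\in\cP}1/T(x)<\infty$;
\item[(b)] for some $B$ and all $L>0$, the set where $|\delta_LG|>B$ is sparse; and
\item[(c)] the number of closed orbits having a given period is bounded independently of the period.
\end{itemize}
Then $\cP$ is finite.
\end{lemma}

\begin{proof}
By (a), (b) and Proposition \ref{arith}, there is $M$ with $c(a)=0$ for $a>M$. By \eqref{coef}, any period of a prime orbit that exceeds $M$ is twice the period of another prime orbit. So every $T(x)$ is a power of $2$ times one of finitely many numbers. If $\cP$ were infinite, infinitely many prime orbits would have periods of the form $2^ia_0$ for a single $a_0$. Any finite collection of these has iterates with a common period, contrary to (c).
\end{proof}

For the rest of this section, assume that
\[ S:=\sum_{x\in\cP}\frac1{T(x)}<\infty. \]

\begin{lemma}\label{bounded}
For every prime $p$ and every regular $t$ we have $d(t;p)\leq 2\beta S$. Moreover, for each $p$ there is an interval $I_p$ such that $d(t;p)=d(t/p;p)$ for all $j\geq1$ and all regular $t\in p^jI_p$.
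\end{lemma}

\begin{proof}
Let $I$ be an interval of regular numbers containing $t$. By Proposition \ref{smith}, $d(t';p)\geq d(t;p)$ for every regular $t'\in p^jI$. By Corollary \ref{depthcor}(i) and Lemma \ref{avg}, the average of $d(t';p)$ over $p^jI$ is at most $2\beta S+o(1)$ as $j\to\infty$. This proves the bound.

The integer-valued function $d(\cdot\,;p)$ therefore attains its maximum on some interval $I_p$ of regular numbers. For regular $t\in p^jI_p$ we have
\[ d(t/p^j;p)\leq\cdots\leq d(t/p;p)\leq d(t;p), \]
and the first term is already the maximum.
\end{proof}

\begin{prop}\label{discrepancy}
Let $B=4\beta S(n+\beta R)$. For every $L>0$, the set where $|\delta_LG|>B$ is sparse.
\end{prop}

\begin{proof}
Fix $L$ and $\ep>0$. Choose an odd prime $p$ and a finite set $\cP_0\subset\cP$ with
\[ \frac{2LS}p<\frac\ep3,\qquad(2L+\beta)\sum_{x\notin\cP_0}\frac1{T(x)}<\frac\ep3. \]
Call $t\in p^jI_p$ \emph{typical} if
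\begin{itemize}
\item[(1)] $t$, $t+L$ and $t+2L$ are regular and lie in $p^jI_p$;
\item[(2)] no orbit $x^k$ with $x\in\cP$ and $p\mid k$ has period in $[t,t+2L]$; and
\item[(3)] every closed orbit with period in $[t,t+2L+\beta]$ is an iterate of a member of $\cP_0$.
\end{itemize}
Apply Lemma \ref{avg} to the families $(pT(x))_{x\in\cP}$ and $(T(x))_{x\notin\cP_0}$. It shows that for large $j$, the points that are not typical make up a proportion less than $\ep$ of $p^jI_p$. So it suffices to prove that $|\delta_LG(t)|\leq B$ for all sufficiently large typical $t$.

Let $t$ be typical, and put $\Psi(s)=\sum_mm\,d_m(s;p)$ for regular $s\in[t,t+2L]$. By (1), (2) and Lemma \ref{bounded}, Proposition \ref{move} applies at every period in $[t,t+2L]$. Thus $\Psi-2G$ is constant on the regular points of this interval, and
\begin{equation}\label{psiG}
\delta_L\Psi(t)=2\,\delta_LG(t).
\end{equation}

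For each of the finitely many slopes $\rho$ of members of $\cP_0$, consider the range of degrees
\[ J_\rho=\{m\in\Z\mid\ |m-\rho t|\leq n+(\beta+2L)R\}. \]
These ranges are disjoint once $t$ is large. Let $s\in[t,t+2L]$ be regular, and suppose that $d_m(s;p)\neq0$. By (3) and Corollary \ref{depthcor}(ii), $m$ lies in one of the ranges $J_\rho$, and for that slope
\begin{equation}\label{near}
|m-\rho s|\leq n+\beta R.
\end{equation}
If $y$ is an iterate of $x\in\cP_0$ with period in $[t,t+2L]$, then \eqref{index} shows that $\mu(y)-1$ and $\mu(y)+1$ both lie in $J_{\rho(x)}$. So by \eqref{moveeq}, each of the numbers
\[ D_\rho=\sum_{m\in J_\rho}d_m(s;p) \]
is independent of $s$. From \eqref{near} and Lemma \ref{bounded} we get
\[ \Big|\Psi(s)-s\sum_\rho\rho D_\rho\Big|\leq2\beta S(n+\beta R). \]
The operator $\delta_L$ annihilates linear functions. Hence $|\delta_L\Psi(t)|\leq8\beta S(n+\beta R)$, and \eqref{psiG} finishes the proof.
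\end{proof}

It is essential here that $B$ depends on none of $L$, $p$ and $\cP_0$. We can now restate and prove Theorem \ref{maincopy}.

\begin{theorem}\label{main}
If $\Sigma\subset\R^{2n}$ is a nondegenerate star-shaped hypersurface with $\sum_{x\in\cP}1/T(x)<\infty$, then $\cP$ is finite.
\end{theorem}

\begin{proof}
We check the hypotheses of Lemma \ref{criterion}. Hypothesis (a) is assumed, and (b) is Proposition \ref{discrepancy}. For (c), suppose that exactly $r$ closed orbits have period $\sigma$, and take regular $t_-<\sigma<t_+$ close to $\sigma$. By Proposition \ref{cross}, the group $H_*(Y^N_{t_+},Y^N_{t_-};\F_2)$ has dimension $2r$, whether the orbits are good or bad. The exact sequence of the pair and Lemma \ref{bounded} give
\[ 2r\leq d(t_-;2)+d(t_+;2)\leq4\beta S. \qedhere \]
\end{proof}

\section{Consequences for filtered symplectic homology}\label{shsec}

We do not need to compare the spaces $Y^N_t$ with symplectic homology, since Lemma \ref{criterion} concerns only the closed orbits. We use the following standard properties, which are the Floer-theoretic counterpart of Proposition \ref{cross}; see \cite{CFHW}, \cite{BO1}, \cite{BO2}. Let $W$ be the domain bounded by the nondegenerate hypersurface $\Sigma$.
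\begin{itemize}
\item[(F1)] The graded vector space $SH^t(W;\F)$ is constant on each interval of regular numbers. If $t_-<t_+$ are regular and $\sigma$ is the only period between them, there is an exact sequence
\[ \cdots\to SH_*^{t_-}\to SH_*^{t_+}\to\bigoplus_{T(y)=\sigma}SH_*(y;\F)\to SH_{*-1}^{t_-}\to\cdots. \]
\item[(F2)] The local group $SH(y;\F)$ vanishes if $y$ is bad and $\F$ does not have characteristic $2$. Otherwise it has a basis $\check y,\hat y$ in degrees $\mu(y)$ and $\mu(y)+1$.
\item[(F3)] The Batalin--Vilkovisky operator $\Delta$, of degree $1$, acts on all of these groups and commutes up to sign with the maps in (F1). For a good orbit $y=x^k$ with $x\in\cP$, it satisfies $\Delta\check y=\pm k\hat y$ and $\Delta\hat y=0$.
\end{itemize}

\begin{theorem}\label{sh}
Suppose that $\dim SH^t(W;\Q)=1$ for all regular $t$, and that $\dim SH^t(W;\F_2)$ is bounded. Then $\cP$ is finite.
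\end{theorem}

\begin{proof}
We may assume that $\cP$ is nonempty. Let $m(t)$ be the degree in which $SH^t(W;\Q)$ is nonzero. The operator $\Delta$ vanishes on this space for reasons of degree. By (F2) and (F3), the kernel and the image of $\Delta$ on the sum of the rational local groups are both spanned by the classes $\hat y$. So the proof of Proposition \ref{move} applies to the sequence in (F1), and each good orbit $y$ kills a class in degree $\mu(y)-1$ and creates one in degree $\mu(y)+1$. It follows that $m(t)-2G(t)$ is constant, and that $m(t)=\mu(y)+1$ just after the period of a good orbit $y$.

Fix $x_0\in\cP$. Its odd iterates are good, so by \eqref{index} the function $2G(t)-\rho(x_0)t$ is bounded on the odd multiples of $T(x_0)$. Since $G$ is nondecreasing, this function is bounded on all of $(0,\infty)$. Therefore $\delta_LG(t)$ is bounded uniformly in $t$ and $L$, which gives hypothesis (b) of Lemma \ref{criterion}.

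For any finite set $\cP_0\subset\cP$, counting odd iterates gives
\[ G(t)\geq\sum_{x\in\cP_0}\Big\lfloor\frac t{2T(x)}\Big\rfloor. \]
Dividing by $t$ and letting $t\to\infty$ shows that $\sum_{x\in\cP_0}1/T(x)\leq\rho(x_0)$, which gives (a).

Finally, by (F1) and (F2) over $\F_2$, the number of closed orbits with a given period is at most $\sup_t\dim SH^t(W;\F_2)$. This is (c), and Lemma \ref{criterion} applies.
\end{proof}

\begin{thebibliography}{CGHHL}

\bibitem[AZ]{AZ} H. Amann and E. Zehnder, \emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 539--603.

\bibitem[BO1]{BO1} F. Bourgeois and A. Oancea, \emph{Symplectic homology, autonomous Hamiltonians, and Morse--Bott moduli spaces}, Duke Math. J. \textbf{146} (2009), 71--174.

\bibitem[BO2]{BO2} F. Bourgeois and A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017), 3849--3937.

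\bibitem[Br]{Br} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CFHW]{CFHW} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology II: Stability of the action spectrum}, Math. Z. \textbf{223} (1996), 27--45.

\bibitem[CGG1]{CGG1} E. \c{C}ineli, V. Ginzburg and B. G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards HZ- and multiplicity conjectures}, arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c{C}ineli, V. Ginzburg and B. G\"urel, \emph{Filtered symplectic homology and closed Reeb orbits}, arXiv:2606.13372.

\bibitem[CGG3]{CGG3} E. \c{C}ineli, V. Ginzburg and B. G\"urel, \emph{On the Hofer--Zehnder conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

\bibitem[CZ]{CZ} C. Conley and E. Zehnder, \emph{Morse-type index theory for flows and periodic solutions for Hamiltonian equations}, Comm. Pure Appl. Math. \textbf{37} (1984), 207--253.

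\bibitem[CGHHL]{CGHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, \emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture}, arXiv:2310.07636.

\bibitem[FP]{FP} R. Fernandes and J. Pering, \emph{On the growth rate of Reeb orbit on star-shaped hypersurfaces}, arXiv:2605.12463.

\bibitem[Fr]{Fr} J. Franel, \emph{Les suites de Farey et le probl\`eme des nombres premiers}, Nachr. Ges. Wiss. G\"ottingen (1924), 198--201.

\bibitem[FH]{FH} J. Franks and M. Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003), 713--756.

\bibitem[GS]{GS} V. Ginzburg and J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. \textbf{29} (2018), 1850071.

\bibitem[Gi]{Gi} A. Givental, \emph{Nonlinear generalization of the Maslov index}, in Theory of singularities and its applications, Adv. Soviet Math. \textbf{1}, Amer. Math. Soc., 1990, 71--103.

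\bibitem[Hi]{Hi} N. Hingston, \emph{On the growth of the number of closed geodesics on the two-sphere}, Int. Math. Res. Not. (1993), 253--262.

\bibitem[Lo]{Lo} Y. Long, \emph{Index theory for symplectic paths with applications}, Progr. Math. \textbf{207}, Birkh\"auser, 2002.

\bibitem[Ra]{Ra} P. Rabinowitz, \emph{Periodic solutions of Hamiltonian systems}, Comm. Pure Appl. Math. \textbf{31} (1978), 157--184.

\bibitem[SZ]{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[Sh]{Sh} E. Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. (2) \textbf{195} (2022), 775--839.

\bibitem[U]{U} M. Usher, \emph{Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds}, Israel J. Math. \textbf{184} (2011), 1--57.

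\bibitem[Vi]{Vi} C. Viterbo, \emph{Equivariant Morse theory for starshaped Hamiltonian systems}, Trans. Amer. Math. Soc. \textbf{311} (1989), 621--655.

\bibitem[Wa]{Wa} Y. Wang, \emph{A solution to the closed geodesic problem for simply connected manifolds}, arXiv:2612.26942.

\bibitem[Was]{Was} A. Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969), 127--150.

\end{thebibliography}
\end{document}
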